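# The additive loss of impartial selection: constant for single nominations, polylogarithmic in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** A group of $n$ agents selects one member on the basis of mutual nominations. No agent may influence its own probability of being selected. The best known bounds on the expected additive loss in nominations were $O(\sqrt n)$ when each agent nominates one other, and $O(n^{2/3}\log^{1/3}n)$ in general. We give a mechanism with loss at most $258+256\ln k$ when each agent makes at most $k$ nominations. We also prove that every mechanism has worst-case loss $\Omega(\sqrt{\log k/\log\log k})$. Hence constant loss is achievable exactly when the number of nominations per agent is bounded.

## 1. Problem and results

Let $V$ be a set of $n\ge2$ agents, and let $1\le k\le n-1$. Let $\mathcal G(n,k)$ be the set of loopless directed graphs on $V$ with all outdegrees at most $k$. An edge $u\to v$ is a nomination, and the edges leaving $u$ form the *ballot* of $u$. Write $d_v(G)$ for the indegree of $v$, and $\Delta(G)=\max_v d_v(G)$. Deleting the ballots of a set $S$ of agents gives the graph $G_{-S}$.

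A *mechanism* assigns selection probabilities $p_v(G)\ge0$ with $\sum_vp_v(G)\le1$. It is *exact* if the sum always equals 1. It is *impartial* if $p_v(G)$ does not depend on the ballot of $v$. Its *loss* on $G$ is
$$\Delta(G)-\sum_v p_v(G)\,d_v(G).$$
Let $\alpha(n,k)$ be the least worst-case loss of an impartial mechanism on $\mathcal G(n,k)$.

The two standard cases are single nominations ($k=1$), due to Holzman and Moulin [8], and approval ballots ($k=n-1$), due to Alon, Fischer, Procaccia and Tennenholtz [1]. The definitions above are those of Caragiannis, Christodoulou and Protopapas [4].

### Previous results

Fischer and Klimm [7] achieved the optimal multiplicative guarantee of $1/2$ for approval ballots. Bousquet, Norin and Vetta [3] showed that the ratio can tend to 1 as $\Delta\to\infty$. To my knowledge, the best additive results are the following.

- Caragiannis et al. [4] achieved loss $O(\sqrt n)$ for single nominations and $O(n^{2/3}\log^{1/3}n)$ for approval ballots. They proved an $\Omega(\sqrt n)$ lower bound for the restricted class of strong sample mechanisms.
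- Cembrano, Fischer, Hannon and Klimm [6] achieved loss $O(n^{(1+\kappa)/2})$ deterministically when $k=O(n^\kappa)$. They also showed that deterministic mechanisms cannot beat $n-1$ for approval ballots.
- For unrestricted randomized mechanisms, only constant lower bounds were known. For example, the two-cycle argument of [1] gives $\alpha(n,k)\ge 1/2$.

In both standard cases, it was therefore open whether the optimal loss is constant, polynomial, or in between.

### New results

**Theorem 1.** For all $n$ and $k$, there is an exact impartial mechanism whose loss on every graph in $\mathcal G(n,k)$ is at most $258+256\ln k$. Its winner can be sampled with polynomially many real arithmetic operations and exponentials.

**Theorem 2.** There are constants $c>0$ and $k_0$ such that, whenever $k_0\le k\le n-1$,
$$\alpha(n,k)\ge c\sqrt{\frac{\ln k}{\ln\ln k}}.$$

| Model | Previous lower bound | Previous upper bound | This paper |
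|---|---|---|---|
| Single nominations, or any fixed $k$ | $\Omega(1)$ | $O(\sqrt n)$ | $\Theta(1)$ |
| Approval ballots | $\Omega(1)$ | $O(n^{2/3}\log^{1/3}n)$ | $\Omega(\sqrt{\log n/\log\log n})$ and $O(\log n)$ |

For any function $k(n)$, the loss $\alpha(n,k(n))$ is thus bounded if and only if $k(n)$ is bounded. By restriction, Theorem 1 also holds when abstention is forbidden.

### The idea

We start from the exact mechanism of Babichenko, Dean and Tennenholtz [2] for selecting a vertex of large progeny in a forest. It has three steps.

1. Sweep a threshold, and share a telescoping amount of probability among the contenders that reach it.
2. Evaluate each vertex's share with its own out-edge deleted.
3. Give the remainder to one designated vertex, and prove that the remainder is nonnegative.

In a forest, the designated vertex is the root of the largest tree, which is optimal and casts no vote. A nomination graph need not have such a vertex. A fixed default, as in [8], may be almost $n$ nominations behind the leader.

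We instead choose the default by a coarser threshold lottery. That lottery has a remainder of its own, which goes to a still coarser default, and so on. A lottery of sharpness $\lambda$ leaves a remainder of $O(\lambda)$, and the cost of all these remainders telescopes.

Three other ingredients have precedents. Exponential weights as a source of stability come from McSherry and Talwar [10]. Stability in one direction only is in the spirit of one-sided differential privacy [9]. Comparing two agents while ignoring their ballots is used in [5].

## 2. A threshold lottery

Write $x_+=\max(x,0)$. For $y\in\mathbb R^V$ and $\theta\in\mathbb R$, define
$$Z(y,\theta)=k+\sum_{u\in V}\bigl(e^{y_u-\theta}-1\bigr)_+,\qquad
\sigma_v(y)=\int_{-\infty}^{y_v}\frac{k\,e^{y_v-\theta}}{Z(y,\theta)^2}\,d\theta .$$

The function $\theta\mapsto k/Z(y,\theta)$ increases continuously from 0 to 1. Except at finitely many points, its derivative is $\sum_{v:\,y_v>\theta}k e^{y_v-\theta}/Z^2$. Hence $\sigma(y)$ is a probability vector.

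The entries of $\sigma(y)$ are positive, and they do not change when a constant is added to all coordinates of $y$. Since $Z$ is nondecreasing in $y$,
$$y'\le y\ \text{ and }\ y'_v=y_v\quad\Longrightarrow\quad \sigma_v(y')\ge\sigma_v(y).\tag{1}$$

For $\lambda\ge0$, put $\sigma^\lambda(G)=\sigma(\lambda d(G))$. In particular, $\sigma^0$ is uniform.

**Lemma 3 (deleting ballots).** For $G\in\mathcal G(n,k)$, $S\subseteq V$ and $v\in V$,
$$\sigma^\lambda_v(G_{-S})\le e^{2\lambda|S|}\,\sigma^\lambda_v(G),\tag{2}$$
$$\sigma^\lambda_v(G_{-S})\ge(1-\lambda|S|)\,\sigma^\lambda_v(G)-\frac\lambda k\,\bigl|\{u\in S:u\to v\}\bigr|.\tag{3}$$

*Proof.* First delete a single ballot, that of $u$. Let $y=\lambda d(G)$ and $y'=\lambda d(G_{-u})$. Then $y'$ is obtained from $y$ by lowering at most $k$ coordinates by $\lambda$.

For every $a\ge0$,
$$(e^{-\lambda}a-1)_+\ge e^{-\lambda}(a-1)_+-(1-e^{-\lambda}).$$
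Indeed, the right side equals $e^{-\lambda}a-1$ if $a\ge1$, and is nonpositive otherwise. Applying this to the lowered coordinates gives
$$Z(y,\theta)\ge Z(y',\theta)\ge k+e^{-\lambda}\bigl(Z(y,\theta)-k\bigr)-k(1-e^{-\lambda})=e^{-\lambda}Z(y,\theta).$$
Since $y'_v\le y_v$, it follows that $\sigma_v(y')\le e^{2\lambda}\sigma_v(y)$.

If $u\not\to v$, then $\sigma_v(y')\ge\sigma_v(y)$ by (1). If $u\to v$, then
$$\sigma_v(y')\ge\int_{-\infty}^{y_v-\lambda}\frac{k e^{y_v-\lambda-\theta}}{Z(y,\theta)^2}\,d\theta
=e^{-\lambda}\sigma_v(y)-\int_{y_v-\lambda}^{y_v}\frac{k e^{y_v-\lambda-\theta}}{Z(y,\theta)^2}\,d\theta
\ge e^{-\lambda}\sigma_v(y)-\frac\lambda k,$$
where the last step uses $Z\ge k$.

Now delete the ballots of $S$ one at a time, and use $e^{-\lambda|S|}\ge1-\lambda|S|$. ∎

Fix $G$. Let $D_v=\Delta(G)-d_v(G)$ be the *gap* of $v$, and let
$$\ell(\lambda)=\sum_v\sigma_v^\lambda(G)\,D_v$$
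be the loss of the lottery. The next lemma bounds this loss over all scales at once.

**Lemma 4 (telescoping).** The function $\ell$ is nonincreasing, and
$$\int_0^\infty\ell(\lambda)\,d\lambda\le1+\ln k.$$

*Proof.* Fix $t\ge 0$ and let $U=\{v:D_v\le t\}$. By translation invariance, $\sigma^\lambda(G)=\sigma(y)$ with $y_v=\lambda(t-D_v)$.

Increase $\lambda$ in two steps. First lower the coordinates outside $U$ to their new values. By (1), this does not decrease the mass of $U$. Then raise the coordinates in $U$ to their new values. By (1), this does not increase the mass of $V\setminus U$. So the probability of a gap greater than $t$ is nonincreasing in $\lambda$, for every $t$. Hence $\ell$ is nonincreasing.

Next, write $\sigma^\lambda(G)=\sigma(-\lambda D)$. For $\theta<0$ and all but finitely many $\lambda$,
$$\frac{\partial}{\partial\lambda}\,\frac{k}{Z(-\lambda D,\theta)}
=\sum_{v:\,-\lambda D_v>\theta}D_v\,\frac{k e^{-\lambda D_v-\theta}}{Z(-\lambda D,\theta)^2}.$$
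The right side is nonnegative, and its integral over $\theta<0$ is $\ell(\lambda)$. Some gap is zero, so $Z(-\lambda D,\theta)\ge\max(k,e^{-\theta})$. By Tonelli's theorem, for every $\Lambda>0$,
$$\int_0^\Lambda\ell(\lambda)\,d\lambda
=\int_{-\infty}^0\left(\frac{k}{Z(-\Lambda D,\theta)}-\frac{k}{Z(0,\theta)}\right)d\theta
\le\int_{-\infty}^0\min(1,ke^\theta)\,d\theta=1+\ln k.\qquad∎$$

## 3. Proof of Theorem 1

### 3.1 The mechanism

Set
$$J=\lceil\log_2n\rceil+1,\qquad\lambda_0=0,\qquad\lambda_j=2^{\,j-J-7}\quad(1\le j\le J).$$

Consider a sequence $(v_0,\dots,v_j)$ of agents, with $0\le j\le J$ and repetitions allowed. For $0\le i\le j$, let
$$I_{ij}=\{r:\max(0,i-2)\le r\le j\},\qquad S_{ij}=\{v_r:r\in I_{ij}\}.$$
Give the sequence the weight
$$W_j(v_0,\dots,v_j)=e^{-16\lambda_j}\prod_{i=0}^{j}\sigma^{\lambda_i}_{v_i}\bigl(G_{-S_{ij}}\bigr).\tag{4}$$
Thus the factor for $v_i$ ignores the ballots of $v_i$, of its two predecessors, and of all its successors.

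The mechanism runs as follows.

1. Draw $v_0$ uniformly.
2. Given $(v_0,\dots,v_j)$ with $j<J$, append agent $u$ with probability
$$\frac{W_{j+1}(v_0,\dots,v_j,u)}{W_j(v_0,\dots,v_j)}$$
and repeat this step. With the remaining probability, stop. Always stop when $j=J$.
3. On stopping, call $v_{j-1}$ and $v_j$ the *finalists*, where $v_{-1}=v_0$. Select the finalist with the larger indegree in $G_{-\{v_{j-1},v_j\}}$, breaking ties in favour of $v_j$.

### 3.2 The mechanism is well defined and exact

We must check that the probabilities in step 2 sum to at most 1.

Appending $u$ adds $u$ to each set $S_{ij}$. By (2), this multiplies the $i$th factor of (4) by at most $e^{2\lambda_i}$. Also by (2), the new factor is at most
$$e^{2\lambda_{j+1}}\,\sigma_u^{\lambda_{j+1}}\bigl(G_{-\{v_{j-1},v_j\}}\bigr),$$
and these bounds sum over $u$ to $e^{2\lambda_{j+1}}$. Therefore
$$\frac{\sum_uW_{j+1}(v_0,\dots,v_j,u)}{W_j(v_0,\dots,v_j)}
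\le\exp\Bigl(-16(\lambda_{j+1}-\lambda_j)+2\sum_{i\le j+1}\lambda_i\Bigr)
\le e^{-8\lambda_{j+1}+4\lambda_{j+1}}\le1.$$
So the process is well defined, and it always selects an agent.

A run needs $O(nJ^2)$ evaluations of $\sigma$. After the substitution $z=e^{-\theta}$, the function $Z$ is piecewise linear in $z$ with at most $n+1$ pieces. Each $\sigma_v$ is then a sum of at most $n$ elementary integrals. This proves the claim about running time.

### 3.3 The mechanism is impartial

Since $W_0=1/n$, the process reaches $(v_0,\dots,v_j)$ with probability $W_j(v_0,\dots,v_j)$. It stops there with probability
$$R_j(v_0,\dots,v_j)=W_j(v_0,\dots,v_j)-\sum_uW_{j+1}(v_0,\dots,v_j,u),\tag{5}$$
where $W_{J+1}=0$.

Both finalists belong to $S_{ij}$ for every $i\le j$, and to $S_{i,j+1}$ for every $i\le j+1$. So $R_j$ does not depend on the ballot of either finalist. Neither does the comparison in step 3.

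The probability $p_v(G)$ is a sum over the sequences in which $v$ is a finalist. Each term is $R_j$ times the indicator that $v$ wins the comparison. No term depends on the ballot of $v$, so the mechanism is impartial.

### 3.4 The loss

Let $m_j=\min(D_{v_{j-1}},D_{v_j})$. Deleting the finalists' ballots lowers the indegree of each finalist by at most 1. So if the process stops at step $j$, the winner has gap at most $m_j+1$.

We compare the process with independent samples. For the rest of this section, $\mathbb E$ refers to **independent** variables $v_i\sim\sigma^{\lambda_i}(G)$, $0\le i\le J$. Put
$$X_j=\frac{W_j(v_0,\dots,v_j)}{\prod_{i\le j}\sigma^{\lambda_i}_{v_i}(G)},\qquad X_{J+1}=0.$$
By (5),
$$\text{loss}\le1+\sum_{j=0}^J\mathbb E\bigl[(X_j-X_{j+1})\,m_j\bigr].\tag{6}$$

**Bounds on $X_j$.** We have
$$\sum_{i\le j}\lambda_i|I_{ij}|\le\lambda_j\sum_{s\ge0}2^{-s}(s+3)=8\lambda_j.\tag{7}$$
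Together with (2) and (4), this gives $X_j\le1$.

For a lower bound, define for $r\ne i$
$$\xi_{ri}=\frac{\mathbf 1[v_r\to v_i]}{k\,\sigma^{\lambda_i}_{v_i}(G)}.$$
By (3) and the absence of loops,
$$\frac{\sigma^{\lambda_i}_{v_i}(G_{-S_{ij}})}{\sigma^{\lambda_i}_{v_i}(G)}
\ge1-\lambda_i|I_{ij}|-\lambda_i\sum_{r\in I_{ij}\setminus\{i\}}\xi_{ri}.$$
If $a_i\ge(1-\delta_i)_+$ with $\delta_i\ge0$, then $\prod_i a_i\ge1-\sum_i\delta_i$. Applying this to the ratios above and to the factor $e^{-16\lambda_j}$ yields
$$1-X_j\le24\lambda_j+\sum_{i\le j}\lambda_i\sum_{r\in I_{ij}\setminus\{i\}}\xi_{ri}.\tag{8}$$
Finally, averaging over $v_i$ alone gives
$$\mathbb E\bigl[\xi_{ri}\mid (v_s)_{s\ne i}\bigr]=\frac{\text{outdegree of }v_r}{k}\le1.\tag{9}$$

**The terms $2\le j<J$ of (6).** This is where having two finalists matters. Given $r\neq i$, choose $s\in\{j-1,j\}$ with $s\ne i$. By (9) and the monotonicity of $\ell$,
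$$\mathbb E[\xi_{ri}\,m_j]\le\mathbb E[\xi_{ri}\,D_{v_s}]\le\ell(\lambda_s)\le\ell(\lambda_{j-1}).$$
Also $\mathbb E[m_j]\le\ell(\lambda_{j-1})$. Using $X_j\le1$, and then (7) and (8) at index $j+1$, we get
$$\mathbb E[(X_j-X_{j+1})m_j]\le\mathbb E[(1-X_{j+1})m_j]\le32\lambda_{j+1}\,\ell(\lambda_{j-1})=128\lambda_{j-1}\,\ell(\lambda_{j-1}).$$

**The terms $j=0,1$.** Here we use $m_j\le n$. By (7)–(9), these two terms total at most
$$32n(\lambda_1+\lambda_2)=\tfrac32\,n\,2^{-J}<1.$$

**The term $j=J$.** This term is at most $\ell(\lambda_J)=128\lambda_J\,\ell(\lambda_J)$.

**Summation.** Since $\ell$ is nonincreasing, $\lambda_j\ell(\lambda_j)\le2\int_{\lambda_j/2}^{\lambda_j}\ell$ for $j\ge1$. These intervals have disjoint interiors. By Lemma 4,
$$\text{loss}\le2+128\sum_{j=1}^J\lambda_j\,\ell(\lambda_j)\le2+256(1+\ln k).$$
This proves Theorem 1. ∎

## 4. Proof of Theorem 2

We construct a random graph with the following property. Once its own ballot is deleted, a typical near-optimal agent is indistinguishable from a member of a much larger group in another random graph. That larger group shares at most one unit of probability, so the original agent can receive very little.

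### 4.1 The random graphs

Fix an integer $L\ge2$, and write $[L]=\{1,\dots,L\}$. For $\tau\in[L]$, set
$$g=16L^2,\qquad\eta_\tau=g^{-2\tau},\qquad a_\tau=g^{2\tau^2-\tau},\qquad N=\sum_{\tau=1}^La_\tau.$$
We will prove that
$$2N+3L\le k\quad\Longrightarrow\quad\alpha(n,k)\ge\frac{L-1}{2}.\tag{10}$$
Since $\ln(2N+3L)=O(L^2\ln L)$, this implies Theorem 2.

Use $N$ *candidates* and $N+3L$ numbered *auxiliary* agents. All other agents are isolated.

For a multiset $A$ of $L$ elements of $[L]$, define a distribution $P_A$ as follows. Independently for each candidate $v$:

- Draw a *type* $\tau_v\in[L]$, with $\Pr(\tau_v=\tau)=a_\tau/N$.
- Independently draw $Y_v$, a sum of independent Bernoulli variables with parameters $\eta_i$, $i\in A$. Define the *height* $h_v=1-2\tau_v+Y_v$.
- Given these, let $v$ nominate each other candidate $u$ independently with probability $1-\eta_{\tau_v}$. Let $x_{vu}$ be the indicator of this nomination.

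Each candidate $v$ is also nominated by the first
$$b_v=N+2L+h_v-\sum_{u\ne v}x_{uv}\tag{11}$$
auxiliary agents, where the sum is over candidates. This is possible because $1-2L\le h_v\le L-1$ gives $0\le b_v\le N+3L$.

Candidate $v$ now has indegree exactly $N+2L+h_v$. Every other agent has indegree 0. All outdegrees are at most $N\le k$.

The expected number of candidates with type $\tau$ and height $h$ is
$$\nu_A(\tau,h)=a_\tau\,P_A(Y_v=h+2\tau-1).$$

### 4.2 An exchange lemma

Fix an impartial mechanism, not necessarily exact. Write $A+\tau$ for the multiset $A$ with one more copy of $\tau$.

**Lemma 5.** Suppose $A+\tau=A'+\tau'$ and $\nu_{A'}(\tau',h)>0$. Under $P_A$, the mechanism selects a candidate of type $\tau$ and height $h$ with probability at most
$$\frac{\nu_A(\tau,h)}{\nu_{A'}(\tau',h)}.$$

*Proof.* We may assume $\nu_A(\tau,h)>0$. Fix a candidate $v$. By (11), the graph $G_{-v}$ is determined by $h_v$, the ballots of the other candidates, and the numbers
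$$h_u-x_{vu}=-2\tau_u+\bigl(Y_u+1-x_{vu}\bigr),\qquad u\ne v.$$

Condition $P_A$ on $(\tau_v,h_v)=(\tau,h)$. The variables $Y_u+1-x_{vu}$ are then independent of each other, and of the types and ballots of the candidates other than $v$. Each is a sum of independent Bernoulli variables with parameters $\eta_i$, $i\in A+\tau$. So the conditional law of $G_{-v}$ depends only on $h$ and $A+\tau$.

This law is therefore the same as the law of $G_{-v}$ under $P_{A'}$ conditioned on $(\tau_v,h_v)=(\tau',h)$. By impartiality, $p_v(G)=p_v(G_{-v})$ has the same conditional expectation in both experiments. Call it $\gamma_v$.

Under $P_{A'}$, the total selection probability is at most 1, so
$$\frac{\nu_{A'}(\tau',h)}N\sum_v\gamma_v\le1.$$
The probability we want to bound equals $\frac{\nu_A(\tau,h)}N\sum_v\gamma_v$. ∎

### 4.3 Counting candidates

From now on, $A=[L]$. For every integer $t\ge0$, a union bound and summation of geometric series give
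$$P_A(Y_v\ge t)\le\sum_{1\le i_1<\dots<i_t}g^{-2(i_1+\dots+i_t)}
=\frac{g^{-t(t+1)}}{\prod_{i=1}^t(1-g^{-2i})}\le2g^{-t(t+1)}.\tag{12}$$

A candidate of type $\tau$ has height $-j$ exactly when $Y_v=t$, where $t=2\tau-1-j$. This is impossible if $t<0$. Direct expansion shows that
$$2\tau^2-\tau-t(t+1)=j^2-2(\tau-j)^2+(\tau-j).$$
The right side equals $j^2$ if $\tau=j$, and is at most $j^2-1$ otherwise. Hence, for $1\le j\le L-1$,
$$\nu_A(j,-j)\le2g^{j^2},\qquad\nu_A(\tau,-j)\le2g^{j^2-1}\quad(\tau\ne j).\tag{13}$$
Taking $j=0$ and using the tail bound (12) gives
$$\sum_{h\ge0}\nu_A(\tau,h)\le\frac2g\qquad\text{for every }\tau\in[L].\tag{14}$$

We also need a lower estimate. Let $A'$ be any multiset of $L$ elements of $[L]$, and let $B$ be a submultiset of $A'$. Consider the event that exactly the Bernoulli variables indexed by $B$ equal 1. Since $\sum_{i\in A'}\eta_i\le L/g^2\le1/2$, this event shows that
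$$P_{A'}(Y_v=|B|)\ge\frac12\prod_{i\in B}\eta_i.\tag{15}$$

**Claim.** Let $1\le j\le L-1$ and $\tau\in[L]$. Under $P_A$, a candidate of type $\tau$ and height $-j$ is selected with probability at most $4/g$.

*Proof.* We choose a type $\tau'$, and obtain $A'$ from $A$ by replacing $\tau'$ with a second copy of $\tau$. Then $A+\tau=A'+\tau'$.

If $\tau\ne j$, take $\tau'=j$. For this type, height $-j$ requires $Y_v=j-1$. Applying (15) with $B=\{1,\dots,j-1\}$ gives
$$\nu_{A'}(j,-j)\ge\tfrac12\,g^{2j^2-j-j(j-1)}=\tfrac12\,g^{j^2}.$$

If $\tau=j$, take $\tau'=j+1$. For this type, height $-j$ requires $Y_v=j+1$. Applying (15) with $B=\{1,\dots,j\}+j$ gives
$$\nu_{A'}(j+1,-j)\ge\tfrac12\,g^{2(j+1)^2-(j+1)-j(j+1)-2j}=\tfrac12\,g^{j^2+1}.$$

In both cases, Lemma 5 and (13) give the bound $4/g$. ∎

### 4.4 Conclusion

By the claim and (14), under $P_A$ the mechanism selects a candidate of height greater than $-L$ with probability at most
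$$\frac{4L(L-1)}g+\frac{2L}g\le\frac{4L^2}g=\frac14.$$

On the other hand, (15) with $B=\varnothing$ gives $\nu_A(1,-1)\ge g/2$. Heights are independent, so the probability that no candidate has height $-1$ is at most $e^{-g/2}\le1/4$.

So with probability at least $1/2$, both of the following hold:

- $\Delta(G)\ge N+2L-1$.
- The mechanism selects nobody, or selects an agent of indegree at most $N+L$.

On this event the realized loss is at least $L-1$, and it is never negative. The expected loss under $P_A$ is therefore at least $(L-1)/2$, and some graph has at least this loss. This proves (10) and Theorem 2. ∎

## 5. Scope and remaining questions

The theorems settle whether constant additive loss is possible in both standard models, and they give the optimal order for every fixed $k$. The constants in Theorem 1 have not been optimized.

For approval ballots, they show that the optimal loss is $(\log n)^{\Theta(1)}$. They do not determine the exponent, which lies between $1/2$ and $1$.

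Impartiality here is the standard condition on selection probabilities. We do not claim that our mechanism is a lottery over deterministic impartial mechanisms. For deterministic mechanisms with single nominations, we do not improve the $O(\sqrt n)$ bound of [6].
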